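\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\ENT}{\mathrm{ENT}}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\bV}{\mathbf V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\,\|\,}
\newcommand{\tv}[1]{\|#1\|_{\rm TV}}

\title{Cutoff for the sweep torus shuffle and for Feistel networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the torus shuffle, tiles on an $n$ by $n$ grid are mixed by rotating rows and columns. We study the version in which all the rows, and then all the columns, are rotated by independent uniform amounts. This is the balanced Feistel network with random round functions, introduced as a model of a block cipher by Luby and Rackoff in 1988.

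A counting argument shows that about $2n$ sweeps are needed to mix the grid. We prove that $(2+o(1))n$ sweeps suffice, so the shuffle has a cutoff in total variation. More generally, from the uniform distribution on any set of arrangements, the shuffle mixes within $o(n)$ sweeps of the counting bound. The main step is to show that, while the grid is far from uniform, almost all of the randomness in the most recent sweeps can be recovered from the arrangement alone.
\end{abstract}

\section{Introduction}

The torus shuffle of Diaconis \cite{diaconis} mixes $N=n^2$ tiles by rotating a random row or column of a square grid by one unit. Blumberg, Morris and Senda \cite{bms} bounded its mixing time by $O(n^3\log^3n)$, and Shang \cite{shang} has since obtained the conjectured order $n^3\log n$. That time scale comes from the slow diffusion of a single tile. If lines can be rotated by arbitrary amounts, one tile mixes immediately, and a different obstacle appears. A rotation moves $n$ tiles but uses only one random number. How efficiently can such moves randomize the whole grid?

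We answer this question for the following shuffle. Let $\Gamma$ be an abelian group of order $n$, and call the elements of $\Omega=\Gamma^2$ {\it sites}. A {\it row sweep} and a {\it column sweep} are the permutations
\[
(x,y)\mapsto(x+f(y),y)\qquad\text{and}\qquad(x,y)\mapsto(x,y+f(x)),
\]
where $f:\Gamma\to\Gamma$ is a uniform random function. The {\it sweep torus shuffle} alternates independent row and column sweeps. Let $A_t$ be the result of the first $t$ sweeps. When $\Gamma=\mathbb Z_n$, a sweep rotates every row, or every column, of the grid. When $\Gamma=\mathbb Z_2^b$, the permutation $A_t$ is the $t$-round Feistel network of Luby and Rackoff \cite{lr}.

Let $\G$ be the symmetric group of $\Omega$ if some sweep is an odd permutation, and the alternating group otherwise. A {\it deck} is a bijection $\xi:\Omega\to\{1,\dots,N\}$, where $\xi_v$ is the tile at site $v$. A permutation $A$ of the sites acts by $A\xi=\xi\circ A^{-1}$. A sweep has only $n^n$ outcomes, which limits how fast a set of decks can grow. Our main theorem says that the shuffle attains this limit.

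\begin{theorem}\label{main}
Let $\xi$ be uniform on a nonempty set $\cS$ of decks, let $A_\infty$ be uniform on $\G$, and suppose that $\xi$ is independent of $A_\infty$ and of the sweeps. Define
\[
\tau:=\frac{\log(N!/|\cS|)}{n\log n},\qquad d(t):=\tv{\mathcal L(A_t\xi)-\mathcal L(A_\infty\xi)}.
\]
Then, as $n\to\infty$, uniformly in $\Gamma$ and $\cS$,
\[
d(t)\ge1-2n^{-n}\quad\text{if }t\le\tau-1,\qquad\qquad
d(t)=o(1)\quad\text{if }t\ge\tau+\frac n{(\log n)^{1/100}}.
\]
\end{theorem}

If $\cS$ is a single deck then $\tau=2n-O(n/\log n)$. Thus {\it the shuffle has a cutoff at $2n$ sweeps.} In particular, a Feistel network on $2b$-bit blocks becomes indistinguishable from a uniform even permutation after $(2+o(1))2^b$ rounds and no sooner, for an unbounded adversary who holds the entire codebook. Taking $\cS$ to be the decks with $q$ given tiles at given sites shows that any $q$ tiles mix after $2q/n+o(n)$ sweeps. This is a cutoff whenever $q$ is of order $N$. We have not tried to optimize the exponent $1/100$.

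The classical results on Feistel networks concern fewer than $n$ tiles. Luby and Rackoff \cite{lr} handled $q\ll\sqrt n$, and Patarin \cite{patarin} handled $q\ll n$. Hoang and Rogaway \cite{hr} reached $q=n^{1-\epsilon}$ by coupling, for many types of network. Even and Goldreich \cite{eg} showed that the rounds generate the alternating group. For the Thorp shuffle, which is the maximally unbalanced network, the order of the mixing time was found only recently \cite{openai}, following work of Morris \cite{morris}. Cutoff at a time set by entropy is known for random Cayley graphs (see \cite{zhu}), and Hough \cite{hough} has proved it for the $n\times n\times n$ Rubik's cube, whose stickers move in orbits of bounded size. As far as we know, the cutoff in Theorem \ref{main} is new.

Like \cite{morris,bms}, we track relative entropy and split it into contributions from single sites. The arguments there extract a bounded amount of entropy from each collision. Here we must account for almost all of the $\log n$ units of entropy in each rotation. We do this by showing that an observer who sees the shuffled deck can nearly reconstruct the recent sweeps, whatever the distribution of the deck before them. Several ingredients are borrowed. Our use of the chain rule is related to the area theorem \cite{akb} and the pinning lemma \cite{montanari}. Reading a trajectory from the marks it leaves recalls the entropy of lamplighter walks \cite{kv}. In the last phase we randomly conjugate a permutation of small support and apply character bounds, as Kassabov does \cite{kassabov}, and we use the multiplicity argument of Sarnak and Xue \cite{sx}.

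Section \ref{bk} collects background. Section \ref{few} treats the motion of $n$ tiles and defines marked lines. Section \ref{lists} studies the conditional distribution of one tile given a random part of the deck. Section \ref{mainsec} contains the main entropy lemma, and Section \ref{large} turns it into a rate of decay for relative entropy. Section \ref{small} handles decks whose relative entropy is already small. Theorem \ref{main} is proved in Section \ref{payoff}.

\section{Background}\label{bk}

Throughout, $n$ is sufficiently large and $\ell:=\log N$. The letters $c$ and $C$ denote positive universal constants. We write $\eps$ for any quantity that tends to $0$ faster than every power of $1/\ell$. All three may change from line to line.

We write $H$, $I$ and $D(\cdot\re\cdot)$ for entropy, mutual information and relative entropy, and we use their standard properties \cite{ct}. Conditioning one of them on an event means computing it under the conditional measure. The {\it density} $\varphi$ of a random deck $\xi$ is taken with respect to the uniform distribution. Define
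\[
\ENT(\xi):=\log N!-H(\xi)=\E\log\varphi(\xi).
\]
The negative part of $\log\varphi(\xi)$ has mean at most $1$, so
\begin{equation}\label{markov}
\P(\log\varphi(\xi)>x)\le(\ENT(\xi)+1)/x\qquad(x>0).
\end{equation}

A {\it word} $W=(f_1,\dots,f_T)$ is the sequence of functions used in $T$ consecutive sweeps, starting in either direction. It has entropy $Tn\log n$. We write $A$ for the product of its sweeps. If $\xi$ is independent of $W$, the {\it gain} of the word is
\[
G(\xi):=\ENT(\xi)-\ENT(A\xi)=I(W;A\xi).
\]
Call $\xi$ {\it $\Delta$-flat} if $e^{\Delta-1}<\varphi\le e^\Delta$ on its support.

\begin{lemma}\label{levels}
Suppose that $\xi$ has density at most $e^{\Delta_1}$. Suppose also that every $\Delta$-flat deck with $\Delta_0\le\Delta\le\Delta_1+5\ell$ has gain at least $\kappa\Delta$, where $\Delta_0,\kappa>0$. Then
\[
G(\xi)\ge\kappa(\ENT(\xi)-\Delta_0-1)-2\ell .
\]
\end{lemma}
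\begin{proof}
Define the level of $\xi$ to be $\lceil\log\varphi(\xi)\rceil$, with all values below $\Delta_0$ merged. The level has entropy at most $2\ell$, so conditioning on it raises $I(W;A\xi)$ by at most $2\ell$. The merged level contributes at most $\Delta_0$ to $\ENT(\xi)$, and the levels of probability less than $N^{-4}$ contribute at most $1$. Given any other level $k$, the deck is $\Delta$-flat for some $\Delta\in[k,k+4\ell]$.
\end{proof}

A {\it $p$-random set} contains each site independently with probability $p$. Let $\rho_\lambda$ be the irreducible representation of $S_N$ indexed by the partition $\lambda$, and let $d_\lambda$ be its dimension. Its {\it depth} is $N-\max(\lambda_1,\lambda'_1)$, where $\lambda'$ is the conjugate partition. We shall use the following published results.

\begin{theorem}[Carlen, Lieb and Loss \cite{cll}]\label{cll}
If $\sigma$ is a uniform random permutation of a finite set, then $\E\prod_vg_v(\sigma(v))\le\prod_v(\E g_v(\sigma(v))^2)^{1/2}$ for all nonnegative functions $g_v$.
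\end{theorem}

Take $g_v$ to be the square root of the density of the $v$th coordinate of some other random permutation. The variational formula for relative entropy then shows that the relative entropies of its coordinates sum to at most twice the relative entropy of the permutation.

\begin{theorem}[Frankston, Kahn, Narayanan and Park \cite{fknp}]\label{spread}
Let $\mathcal U$ be an increasing family of subsets of $\Omega$. Suppose that some random element $X$ of $\mathcal U$ satisfies $\P(S\subset X)\le\kappa^{|S|}$ for all $S$. If $p\ge C\kappa\log N$, then a $p$-random set lies in $\mathcal U$ with probability at least $1/2$.
\end{theorem}

\begin{theorem}[Roichman \cite{roichman}]\label{char}
There are constants $b_0>0$ and $c_0<1$ with the following property. If $\pi$ moves $s$ sites and $\lambda$ has depth $r$, then $|\mathrm{tr}\,\rho_\lambda(\pi)|/d_\lambda\le\max(c_0,1-r/N)^{b_0s}$.
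\end{theorem}

We also need two consequences of Young's rule. Suppose $\lambda_1=N-r$. Then $\rho_\lambda$ occurs in the action on $q$-tuples of distinct sites for every $q\ge r$. If $3r\le N$, its multiplicity for $q=2r$ is at least $\binom{2r}r\ge2^r$. Since $\rho_{\lambda'}=\mathrm{sgn}\otimes\rho_\lambda$, the first fact shows that the sum of $d_\lambda^2$ over depths at most $r$ is at most $2N^{2r}$.

\section{Sweeps and marked lines}\label{few}

We first show that $n$ tiles mix quickly. The proof adapts the coupling method of \cite{mrs,hr}. The {\it lines} of a sweep are the rows or columns that it rotates.

\begin{lemma}\label{ntiles}
There is an integer $t_0$ with $3\le t_0\le C\ell$ such that the following holds for $t\ge t_0$. The image under $A_t$, or under $A_t^{-1}$, of any tuple of at most $n$ distinct sites is within $N^{-10}$ of uniform in total variation. If $\G$ is the symmetric group, the same holds for the image together with $\mathrm{sgn}(A_t)$.
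\end{lemma}
\begin{proof}
Color at most $n$ tiles red and condition on their trajectories. Call a line of a sweep {\it empty} if it holds no red tile. The shifts of the empty lines remain independent and uniform. One further tile therefore follows a Markov chain that preserves the uniform distribution on the sites not occupied by red tiles. We couple two copies of this chain so that, averaging over the red trajectories, they meet within four sweeps with probability at least $c$ from any configuration.

The number of red tiles entering a given line of the next sweep is a sum of independent indicators with mean at most $1$. So with probability $1-o(1)$, no line of the second or third sweep holds more than $n/10$ red tiles. Let $k_1,\dots,k_n$ denote the numbers of red tiles in the lines of the current sweep.

In the second sweep, move both copies by the same permutation. With probability at least $4/5$, neither copy enters the same new line as a red tile from the other's line. The remaining lines send no red tile to either new line with probability at least $\prod(1-2k_i/n)\ge e^{-3}$. Both copies are then in empty lines. In the third sweep, give them the same uniform new coordinate. They now share a line, which is empty with probability at least $\prod(1-k_i/n)\ge e^{-2}$. In that case the fourth sweep can make them meet.

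After $C\ell$ sweeps the coupling has failed with probability at most $N^{-12}$. Adding the tiles one at a time proves the first claim. It applies to $A_t^{-1}$ because this is also a product of independent alternating sweeps. The argument also shows that some line is empty at some time, except with probability $N^{-12}$. If $\G$ is the symmetric group, the shift of that line makes the sign uniform.
\end{proof}

From here to the end of Section \ref{large}, the word $W$ has length $T$, where
\[
T:=\lceil ne^{-\sqrt\ell}\,\rceil,\qquad\delta:=T/n,\qquad M:=Tn=\delta N,\qquad j:=\lfloor\ell^{1/4}\rfloor .
\]
Thus $H(W)=M\ell/2$. Fix distinct $c_1,\dots,c_j\in\Gamma$. For $t_0<t\le T$, call the line of sweep $t$ with index $c_i$ a {\it marked line of class $i$}. A tile {\it meets} this line if it lies on it during sweep $t$. Let $U_i$ be the set of starting sites of the tiles that meet a marked line of class $i$. Let $U:=U_1\cup\dots\cup U_j$, so that $|U|\le jM$.

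\begin{lemma}\label{marked}
For all $S\subset\Omega$ we have $\P(S\subset U_i)\le\delta^{|S|}$. For $v\ne w$ we have $\P(v,w\in U)\le2j^2\delta^2$.
\end{lemma}
\begin{proof}
Given the first $t-2$ sweeps, $k$ specified tiles all lie on a specified line of sweep $t$ with probability at most $n^{-k}$. Indeed, this is impossible if two of them share a line of sweep $t-1$, and otherwise their shifts are independent. Summing over the at most $T^{|S|}$ assignments of times to $S$ gives the first bound. For the second, sum over the times and classes of $v$ and $w$. A term with two different times is at most $n^{-2}$. A term with equal times is at most $2n^{-2}$, by Lemma \ref{ntiles}.
\end{proof}

\section{Lists}\label{lists}

In this section and the next, $\xi$ is a $\Delta$-flat deck, independent of $W$, and
\[
d:=\Delta/N\ge\ell^{-320}.
\]
Note that $d\le\ell$. For a set $S$ of sites, let $L_v^S$ be the conditional distribution of $\xi_v$ given $\xi_{S\setminus\{v\}}$. Think of it as a weighted list of the tiles that might be at $v$.

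Let $\theta_0:=\ell^{-322}$ and $\Lambda:=\log(1/\theta_0)$. Choose $\theta\in[\theta_0,1-\theta_0]$ with density proportional to $1/(1-\theta)$, and let $K$ be a $\theta$-random set, independently of $(W,\xi)$. Define
\[
L_v:=L_v^K,\qquad\bar L:=\frac1N\sum_vL_v,\qquad b:=\frac1N\sum_vD(L_v\re\bar L).
\]
Thus $b$ measures how much the lists at different sites differ. Let $h(\theta)$ be the average of $H(\xi_v\mid\xi_{S\setminus\{v\}})$ over a uniform site $v$ and a $\theta$-random set $S$. This function is nonincreasing. Revealing the sites in the order of independent uniform labels gives $H(\xi)=N\int_0^1h$.

\begin{lemma}\label{bias}
The event $\cE:=\{b\ge d/(4\Lambda)\}$ is independent of $W$, and $\P(\cE)\ge1/(20\Lambda)$.
\end{lemma}
\begin{proof}
The event depends only on $(K,\xi)$. Let $u$ be the uniform distribution on the tiles that do not appear in $\xi_K$, and put $b':=N^{-1}\sum_{v\notin K}D(L_v\re u)$. The lists with $v\notin K$ average to $u$, so $b\ge b'$.

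Let $h_0$ be the function $h$ for a uniform deck. Then $0\le h_0-h\le\ell$ and $N\int_0^1(h_0-h)=\ENT(\xi)\ge\Delta-1$. Since $\E(b'\mid\theta)=(1-\theta)(h_0(\theta)-h(\theta))$, we get
\[
\E b'\ge\frac1\Lambda\int_{\theta_0}^{1-\theta_0}(h_0-h)\ge\frac d{2\Lambda}.
\]
Except with probability $e^{-\Delta}$, the marginal density of $\xi_K$ at its observed value is at least $e^{-\Delta}$. The rest of the deck then has conditional density at most $e^{2\Delta}$, and Theorem \ref{cll} gives $b'\le4d$. Since always $b'\le\ell$, the lemma follows from the bound on $\E b'$.
\end{proof}

Next we show that hiding or revealing the tiles that meet marked lines hardly changes their lists. The set $U$ is not a product random set, but Lemma \ref{marked} lets us compare it with one.

\begin{lemma}\label{stable}
Suppose that the sets $S_v$ are determined by $(W,K)$ and satisfy $K\setminus U\subset S_v\subset K\cup U$. Then
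\[
\E\sum_{v\in U}\tv{L_v^{S_v}-L_v}^{1/2}\le\eps M .
\]
\end{lemma}
\begin{proof}
For a fixed set $S$, let $\phi_v(S)$ be the average over $K$ of
\[
H(\xi_v\mid\xi_{(K\setminus S)\setminus\{v\}})-H(\xi_v\mid\xi_{(K\cup S)\setminus\{v\}}).
\]
This lies in $[0,\ell]$, increases with $S$, and does not depend on whether $v\in S$. Let $p:=\exp(-\ell^{1/4}/10)$, and let $m_v$ be the mean of $\phi_v$ on a $p$-random set. Then
\[
\frac1N\sum_vm_v\le\E\big[h(\theta-p)-h(\theta+p)\big]\le2p\ell/\theta_0=\eps.
\]
By Markov's inequality, a $p$-random set lies in the increasing family $\mathcal U_v:=\{S:\phi_v(S)>3m_v\}$ with probability at most $1/3$.

Let $\eta:=\exp(-\ell^{1/8})$. We claim that $\P(v\in U,\ U\in\mathcal U_v)\le\eta\delta$. Suppose not, and condition on this event. Let $S$ be a nonempty set with $v\notin S$. If $S\subset U$, then some $U_i$ contains at least $|S|/j$ points of $S$. By Lemma \ref{marked}, the conditional probability that $S\subset U$ is at most
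\[
(\eta\delta)^{-1}\min\big(2j^2\delta^2,\ j2^{|S|}\delta^{|S|/j}\big)\le\delta^{|S|/(8j)}.
\]
Here we use the first term when $|S|\le4j$ and the second otherwise. Since $C\ell\delta^{1/(8j)}\le p$, Theorem \ref{spread} applied to $U\setminus\{v\}$ gives a contradiction. This proves the claim. Since $\P(v\in U)\le j\delta$, it follows that
\[
\E\sum_{v\in U}\phi_v(U)\le\sum_v(3m_vj\delta+\ell\eta\delta)=\eps M.
\]
Given $W$, the means of $D(L_v^{K\cup U}\re L_v^{S_v})$ and $D(L_v^{K\cup U}\re L_v)$ are both at most $\phi_v(U)$. Pinsker's inequality gives the lemma with the exponent $2$ in place of $1/2$. H\"older's inequality and $|U|\le jM$ finish the proof.
\end{proof}

\section{Main Entropy Lemma}\label{mainsec}

Write $Y:=A\xi$ and $G:=G(\xi)$. The following lemma says that the shuffled deck nearly determines the word.

\begin{lemma}\label{mainlemma}
With $\xi$, $d$ and $\cE$ as in Section \ref{lists},
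\[
H(W\mid Y,\cE)\le\ell^{-0.09}H(W)+\ell^{0.86}\,G/d .
\]
\end{lemma}

\noindent{\bf Method of Proof.}
To determine the word, it is enough to know where the tiles of each marked line of one class end up. In Stage 1 we find a class for which an observer who does not know $W$ can predict the lists of these tiles. In Stage 2 we rotate the marked lines of that class by an extra amount $a$. This slides their lists along the lines and disturbs no other tile, so the observer can still predict them. As $a$ varies, each final site of such a tile receives a sequence of lists, which we call its {\it fingerprint}. Two sites that come from the same marked line have fingerprints that are translates of each other. In Stage 3 the observer matches fingerprints and reassembles the lines.

\begin{proof}
Choose $g_1,\dots,g_k\in\Gamma$, with $k\le C\log\ell$, that generate a subgroup of order at least $\ell$. Let $J:=\lceil4\Lambda\ell^{1.1}/d\rceil$, fix $F\subset\Gamma$ with $|F|=J$, and put $\cA:=F\cup(F+g_1)\cup\dots\cup(F+g_k)$. Note that $|\cA|$ is at most a fixed power of $\ell$.

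\medskip\noindent{\bf Stage 1 Analysis.}
The set $K':=A(K)$ is independent of $(W,\xi)$. Let $V_0:=\emptyset$, $V_i:=A(U_1\cup\dots\cup U_i)$ and $\bV:=(V_1,\dots,V_j)$. Let $Z_i$ consist of $K'$, $V_i$, $V_j$ and the restriction of $Y$ to $(K'\cup V_j)\setminus V_i$. The chain rule, applied in the order $i=j,\dots,1$, gives
\[
\sum_{i=1}^jI(W;Y_{V_i\setminus V_{i-1}}\mid\bV,Z_i)\le I(W;Y\mid\bV,K')\le H(Y)-H(Y\mid W)=G.
\]
So we can fix $i$ such that, with $B:=V_i\setminus V_{i-1}$ and $Z:=Z_i$,
\begin{equation}\label{band}
I(W;Y_B\mid\bV,Z)\le G/j .
\end{equation}
Fix an order on $\Omega$. For $x\in B$, let $Q^\circ_x$ be the distribution of $Y_x$ given $\bV$, $Z$ and the tiles at the earlier sites of $B$. If we also condition on $W$, it becomes a list $L_v^{S_v}$, where $v=A^{-1}x$ and $K\setminus U\subset S_v\subset K\cup U$. By the chain rule, the left side of (\ref{band}) equals $\E\sum_{x\in B}D(L_v^{S_v}\re Q_x^\circ)$.

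Let $Q_x$ be the mixture of $Q_x^\circ$ and the uniform distribution, with weight $1/N$ on the latter. For $x\notin B$ let $Q_x$ be uniform. Replacing $Q^\circ_x$ by $Q_x$ adds at most $2/N$ to a relative entropy. Since $Q_x\ge N^{-2}$, any two distributions $L,L'$ on the tiles satisfy
\begin{equation}\label{cont}
D(L\re Q_x)\le2\ell,\qquad|D(L\re Q_x)-D(L'\re Q_x)|\le C\ell\,\tv{L-L'}^{1/2}.
\end{equation}
Hence Lemma \ref{stable} gives
\begin{equation}\label{predict}
\E\sum_{x\in B}D\big(L^{K\setminus U}_{A^{-1}x}\,\big\|\,Q_x\big)\le G/j+\eps M .
\end{equation}

\medskip\noindent{\bf Stage 2 Analysis.}
For $a\in\cA$, obtain $W^a$ from $W$ by adding $a$ to $f_t(c_i)$ for all $t_0<t\le T$. Then $W^a$ has the same distribution as $W$. The trajectory of a tile is unchanged until it meets a marked line of class $i$. It follows that $U$, $V_i$, $V_j$ and $Z$ are the same for $(W^a,K',\xi)$ as for $(W,K',\xi)$. The same is true of $K\setminus U=A^{-1}(K')\setminus U$.

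Given $(W,Z)$, let $\xi$ and $\xi^a$, $a\in\cA$, be independent and identically distributed. A superscript $a$ will mark an object of Stage 1 computed from $(W^a,K',\xi^a)$. This triple has the same distribution as $(W,K',\xi)$, so (\ref{band}) and (\ref{predict}) hold for it. It also has the same $Z$, and hence the same lists $L_v^{K\setminus U}$ for $v\in U$.

Let $\cI:=\{t_0+1,\dots,T\}\times\Gamma$, so that $M/2\le|\cI|\le M$. For $(t,s)\in\cI$, consider the tile that lies at position $s$ of the marked line of class $i$ just before sweep $t$ of $W$. Let $v(t,s)$ be its starting site and $x(t,s)$ its final site. Call $(t,s)$ {\it clean} if this tile meets no other marked line. If $s$ is uniform, the index of its line in any other sweep is uniform. So a uniform element of $\cI$ fails to be clean with probability at most $j\delta$.

Suppose that $(t,s)$ and $(t,s-a)$ are both clean. Under $W^a$, the tile from $v(t,s-a)$ follows its old trajectory before sweep $t$, and follows the old trajectory of the tile from $v(t,s)$ after it. Thus
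\begin{equation}\label{slide}
x(t,s)\in B\cap B^a\qquad\text{and}\qquad(A^a)^{-1}x(t,s)=v(t,s-a).
\end{equation}
Distinct clean indices belong to distinct tiles. Combining (\ref{cont}), (\ref{predict}), (\ref{slide}) and Lemma \ref{stable}, we find that for a uniform $(t,s)\in\cI$ and each $a\in\cA$,
\begin{equation}\label{persite}
\E\,D\big(L_{v(t,s-a)}\,\big\|\,Q^a_{x(t,s)}\big)\le\frac{2G}{jM}+\eps .
\end{equation}

Give the observer the data
\[
\cO:=\big(\bV,\ Z,\ (\bV^a)_{a\in\cA},\ (Y^a_{B^a})_{a\in\cA}\big).
\]
These determine every $Q^a_x$. We now bound what they reveal about $W$ beyond $Y$.
\begin{itemize}
\item The set $K'$ is independent of $(W,Y)$.
\item The sets $\bV$ amount to a labeling of at most $jM$ sites with $j$ labels. So $H(\bV)\le jM\log(e/\delta)\le2\ell^{3/4}M$. Together with $K'$ and $Y$, they determine $Z$.
\item The labelings $\bV^a$ and $\bV$ agree outside $A(U_i)$ and at the sites in (\ref{slide}). They differ at no more than $2j\delta M$ sites on average, so $H(\bV^a\mid\bV)\le\eps M$.
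\item Given $(W,Z)$, the blocks $Y^a_{B^a}$ are independent of each other and of $Y$. The further information in them is therefore at most
\[
\sum_{a\in\cA}\big[H(Y^a_{B^a}\mid\bV^a,Z)-H(Y^a_{B^a}\mid W,Z)\big]\le|\cA|\,G/j,
\]
by (\ref{band}).
\end{itemize}
Conditioning on the indicator of $\cE$ raises a mutual information by at most $\log2$. So Lemma \ref{bias} gives
\begin{equation}\label{cost}
I(W;\cO\mid Y,\cE)\le C\Lambda\big(\ell^{3/4}M+kJG/j\big).
\end{equation}

\medskip\noindent{\bf Stage 3 Analysis.}
Throughout this stage we condition on $\cE$. Let $\Theta$ denote all the random variables defined so far, and let $\iota=(t,s)$ be an independent uniform element of $\cI$. Given $\iota$ and $\Theta$, draw $y=(y_a)_{a\in F}$ from the fingerprint
\[
\Phi_\iota:=\bigotimes_{a\in F}L_{v(t,s-a)}.
\]
We first show, by Shannon's random coding argument, that
\begin{equation}\label{decode}
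H(\iota\mid y,\Theta)\le C\ell^{0.9}.
\end{equation}
Give $\iota'=(t',s')$ the score $\sum_{a\in F}\log\big(L_{v(t',s'-a)}(y_a)/\bar L(y_a)\big)$, and call $\iota'$ a {\it candidate} if its score is at least $\ell$. Say that $\iota'$ {\it overlaps} $\iota$ if $v(t',s'-a')=v(t,s-a)$ for some $a,a'\in F$. The expected number of such $\iota'$ is at most $J^2(1+\delta)$.

Now condition on $K$, $\xi$, $\iota$ and the sweeps after time $t_0$. This fixes the lists and the overlaps, and leaves the first $t_0$ sweeps uniform. By Lemma \ref{ntiles}, we may treat any $2J$ or fewer distinct sites $v(\cdot,\cdot)$ as independent and uniform. This costs a factor of $2$ and an additive $N^{-10}$ in probabilities.

For independent uniform sites, the exponential of the score of a nonoverlapping index has mean $1$. Such an index is therefore a candidate with probability at most $3/N$. The score of $\iota$ itself is a sum of $J$ independent terms of mean $b$. Each has second moment at most $C\ell b$, because $r\log^2r\le C\ell(r\log r-r+1)$ for $0\le r\le N$. On $\cE$ we have $Jb\ge\ell^{1.1}$. By Chebyshev's inequality, $\iota$ fails to be a candidate with probability at most $C\ell^{-0.1}$. The expected number of candidates is at most $2J^2+3$, and (\ref{decode}) follows.

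Next fix $g\in\{g_1,\dots,g_k\}$, and put $X:=x(t,s)$ and $X':=x(t,s+g)$. The observer can predict $y$ from $X$ using $\bigotimes_{a\in F}Q^a_X$, or from $X'$ using $\bigotimes_{a\in F}Q^{a+g}_{X'}$. By (\ref{persite}) and Lemma \ref{bias}, the mean relative entropy of $\Phi_\iota$ with respect to either prediction is at most
\[
\zeta:=C\Lambda JG/(jM)+\eps.
\]
So $H(y\mid X,\cO)$ and $H(y\mid X',\cO)$ are both at most $H(y\mid\iota,\Theta)+\zeta$. The first bound gives $I(X';y\mid X,\cO)\le\zeta$. Since $X'\in V_j$, the second gives
\begin{align*}
H(X'\mid y,\cO)&=H(X'\mid\cO)+H(y\mid X',\cO)-H(y\mid\cO)\\
&\le\log(jM)+\zeta-I(\iota;y\mid\Theta)\\
&\le\log(2j)+\zeta+H(\iota\mid y,\Theta).
\end{align*}
Adding these two estimates and using (\ref{decode}), we get
\begin{equation}\label{neighbor}
H(X'\mid X,\cO)\le2\zeta+C\ell^{0.9}.
\end{equation}

We can now encode all the sites $x(t,s)$, given $\cO$. In each coset of $\langle g_1,\dots,g_k\rangle$, fix a rooted spanning tree whose edges, directed away from the root, have the form $s\to s+g$ with $g\in\{g_1,\dots,g_k\}$. The sites at the roots cost at most $(M/\ell)\ell=M$ in all. Along each edge, encode $x(t,s+g)$ using the conditional distribution of $X'$ given $\cO$ and $X=x(t,s)$. By (\ref{neighbor}), the edges cost at most $kM(2\zeta+C\ell^{0.9})$ on average.

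Finally, specify the first $t_0+1$ sweeps and all the values $f_t(c_i)$, at a cost of $\eps M$. Then $W$ is determined by backward induction. Indeed, suppose that the sweeps after $t+1$ are known, where $t_0<t<T$. The sites $x(t,\cdot)$ then show where sweep $t+1$ sends each point of line $c_i$ of sweep $t$. This line crosses every line of sweep $t+1$, so $f_{t+1}$ is determined. Hence
\[
H(W\mid\cO,\cE)\le Ck\big(\ell^{0.9}M+\Lambda JG/j\big).
\]
Adding (\ref{cost}) gives
\[
H(W\mid Y,\cE)\le C(\log\ell)^3\big(\ell^{0.9}M+\ell^{0.85}G/d\big).
\]
Since $H(W)=M\ell/2$, this proves the lemma.
\end{proof}

\section{Sweeps/entropy theorem}\label{large}

\begin{theorem}\label{gain}
Let $W$ be a word of length $T$, independent of the deck $\xi$.
\begin{enumerate}
\item[(a)] If the density of $\xi$ is at least $\exp(N\ell^{0.95})$ on its support, then $G(\xi)\ge(1-\ell^{-0.08})H(W)$.
\item[(b)] If $\xi$ is $\Delta$-flat with $N\ell^{-320}\le\Delta\le N\ell^{0.97}$, then $G(\xi)\ge\ell^{-0.98}H(W)\Delta/N$.
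\end{enumerate}
\end{theorem}
\begin{proof}
For (b), we are done if $\ell^{0.86}G/d\ge H(W)/4$. Otherwise Lemma \ref{mainlemma} gives $H(W\mid Y,\cE)\le H(W)/2$. Since $\cE$ is independent of $W$, we then have
\[
G\ge\P(\cE)H(W)/2-\log2\ge\ell^{-0.01}H(W),
\]
which also suffices.

For (a), let $P(w\mid y)$ be the conditional distribution of $W$ given $Y$, and define
\[
\psi(z):=\E\big[-\log P(W\mid Y)\bigm|\xi=z\big].
\]
Let $\mathcal B$ be an event determined by $\xi$ and by further randomness independent of $(W,\xi)$. The measure conditioned on $\mathcal B$ has relative entropy $\log(1/\P(\mathcal B))$ with respect to $\P$. So
\begin{equation}\label{regret}
\E[\psi(\xi)\mid\mathcal B]\le H(W\mid Y,\mathcal B)+\log(1/\P(\mathcal B)).
\end{equation}
Call $z$ {\it bad} if $\psi(z)>3\ell^{-0.09}H(W)$. Suppose that $\xi$ is bad with probability at least $1/N$. Then the bad decks with some one value of $\lceil\log\varphi\rceil$ have probability at least $N^{-3}$. Conditioned on this set, $\xi$ is flat with $d\ge\ell^{0.95}$, and its gain is at most $H(W)$. Applying Lemma \ref{mainlemma} to it produces an event $\mathcal B$ on which $\xi$ is bad, with
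\[
\P(\mathcal B)\ge N^{-4}\qquad\text{and}\qquad H(W\mid Y,\mathcal B)\le2\ell^{-0.09}H(W).
\]
This contradicts (\ref{regret}). So the bad decks have probability less than $1/N$. By (\ref{regret}) again, they contribute at most $H(W)/N+1$ to $\E\psi(\xi)=H(W\mid Y)$. Thus $H(W\mid Y)\le4\ell^{-0.09}H(W)$, which proves (a).
\end{proof}

\section{Decks of small relative entropy}\label{small}

Theorem \ref{gain} brings the relative entropy down to about $N\ell^{-320}$. We must remove the rest in $o(n)$ sweeps. In this section words have length $t_0+1$.

\begin{theorem}\label{smallgain}
If $\xi$ is $\Delta$-flat with $n\ell^{-5}\le\Delta\le N\ell^{-310}$, then $G(\xi)\ge\ell^7\Delta/n$.
\end{theorem}

The idea is that an extra rotation inside the word acts on the final deck as a kind of noise, and yet preserves its distribution. If the gain is small, this noise is almost independent of the deck. That is impossible unless the deck is close to uniform.

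Let $m:=2\lfloor\ell^{15}\rfloor$. Fix $a\in\Gamma\setminus\{0\}$ and a set $R\subset\Gamma$ of size $m$. Let $\pi$ rotate each row with index in $R$ by $a$. This is an even permutation.

\begin{lemma}\label{noise}
Let $g=(S_3S_2S_1)\pi(S_3S_2S_1)^{-1}$, where $S_1,S_2,S_3$ are independent column, row and column sweeps, respectively. If $\lambda$ has depth $r$ with $n\ell^{-7}\le r\le N\ell^{-300}$, then
\[
\|\E\rho_\lambda(g)\|\le\exp(-\ell^{10}r/n).
\]
\end{lemma}

We postpone the proof of the lemma and first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{smallgain}]
Put $\gamma:=\ell^8\Delta/n\ge\ell^3$, and suppose for a contradiction that $G\le\gamma/20$. By symmetry we may assume that the word ends with a column sweep. Let $g_1$ be the conjugate of $\pi$ by the last three sweeps. Let $\pi_2$ rotate one line of the first sweep by $a$, and let $g_2$ be its conjugate by the last $t_0$ sweeps. Both $g_1A$ and $g_2A$ arise from $A$ by adding a fixed function to the shifts of one sweep. So $g_1Y$ and $g_2Y$ have the same distribution as $Y=A\xi$.

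Form a Markov chain $Y,Y',Y''$ in which $(Y,Y')$ is distributed as $(Y,g_1Y)$ and $(Y',Y'')$ is distributed as $(Y,g_2Y)$. Compare it with a reference chain that also starts from $Y$. The reference chain applies an independent copy of $g_1$ and then an independent uniform conjugate of $\pi_2$. We have $I(g_1;Y)\le G$ and $I(g_2;Y)\le G$. By Lemma \ref{ntiles}, $g_2$ has relative entropy at most $1$ with respect to a uniform conjugate. So the first chain has relative entropy at most $2G+1$ with respect to the second.

The two steps of the reference chain define an operator $P$ on functions of the deck. It has norm at most $e^{-\gamma}$ in every representation of depth at least $\Delta/(8\ell)$. This follows from Lemma \ref{noise} for depths up to $N\ell^{-300}$, and from Theorem \ref{char} for greater depths.

Let $\varphi$ be the density of $Y$, so that $\log\varphi\le\Delta$ and $\E\log\varphi(Y)\ge\Delta-1-G$. Let $\mathcal D:=\{\log\varphi\ge\Delta-\gamma/3\}$. By Markov's inequality $\P(Y\in\mathcal D)\ge4/5$, and so $\P(Y,Y''\in\mathcal D)\ge3/5$. The uniform measure $u$ of $\mathcal D$ is at most $e^{\gamma/3-\Delta}$. The projection of $\one_{\mathcal D}$ on the depths less than $\Delta/(8\ell)$ has squared norm at most $u^2\sum d_\lambda^2\le2e^{\Delta/4}u^2$. In the reference chain, the event $\{Y,Y''\in\mathcal D\}$ therefore has probability at most
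\[
e^\Delta\langle\one_{\mathcal D},P\one_{\mathcal D}\rangle\le e^\Delta u\big(e^{-\gamma}+2e^{\Delta/4}u\big)\le e^{-\gamma/2}.
\]
It follows that $2G+1\ge\frac35\cdot\frac\gamma2-\log2$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{noise}]
Since $g$ is even, we may assume that $\lambda_1=N-r$. Let $q:=2r$, $p:=m/n$ and $\gamma:=pq/\ell^3\ge\ell^5$. Let $\mathcal X$ be the set of $q$-tuples of distinct sites, with uniform measure $u$.

\begin{claim}\label{sets}
Let $z$ be uniform in $\mathcal X$ and independent of $g$. If $X_0,X_1\subset\mathcal X$ and $u(X_0)\le e^{-q/10}$, then
\[
\P(z\in X_0,\ gz\in X_1)\le e^{-\gamma}\sqrt{u(X_0)u(X_1)}.
\]
\end{claim}

Assume the claim for now. Let $P$ be the operator on $L^2(u)$ that moves a probability density $\varphi$ by $g$. Write $\varphi=\varphi_0+\varphi_1$, where $\varphi_0=\varphi\,\one(\varphi\le e^{q/10})$. Then $\|\varphi_0\|\le e^{q/20}$, and the support of $\varphi_1$ has measure at most $e^{-q/10}$. To bound $\langle P\varphi_1,\psi\rangle$ for a nonnegative unit vector $\psi$, first discard the values of $\psi$ below $e^{-\gamma}$, which contribute at most $e^{-\gamma}$. Then split each of the two functions into at most $N^2$ dyadic level sets and apply the claim. This gives $\|P\varphi_1\|\le5N^4e^{-\gamma}\|\varphi\|$, and hence
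\[
\|P^*P\varphi\|\le e^{q/20}+e^{-\gamma/2}\|\varphi\|.
\]
The density of a point mass has norm at most $N^{q/2}$. After $t:=\lceil q\ell/\gamma\rceil$ applications of $P^*P$, its norm is at most $3e^{q/20}$. Since $\rho_\lambda$ has multiplicity at least $2^r$,
\[
2^r\|\E\rho_\lambda(g)\|^{4t}\le\mathrm{tr}\,(P^*P)^{2t}\le9e^{r/5}.
\]
So $\|\E\rho_\lambda(g)\|\le\exp(-\gamma/(40\ell))\le\exp(-\ell^{10}r/n)$.
\end{proof}

\begin{proof}[Proof of Claim \ref{sets}]
Suppose that the claim fails. Let $\widetilde\P$ be $\P$ conditioned on $\{z\in X_0,\ gz\in X_1\}$, and put $D_k:=-\log u(X_k)$. Then
\begin{equation}\label{tilt}
D(\widetilde\P\re\P)\le\gamma+\tfrac12(D_0+D_1).
\end{equation}
The conditioning event has probability at most $u(X_1)$, and it follows that $\P(gz\in X_1\mid z\in X_0)\ge e^{-2\gamma}$. Call an event {\it rare} if its probability under $\P$, given any $z\in X_0$, is at most $Ce^{-pq}$. A rare event has probability at most $Ce^{2\gamma-pq}=\eps$ under $\widetilde\P$.

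Put $S:=S_3S_2$, $w:=S^{-1}z$ and $w':=S^{-1}gz=S_1\pi S_1^{-1}w$. Let $f$ be the function defining $S_1$. A tile at $w_i=(x,y)$ moves if and only if $y-f(x)=s$ for some $s\in R$. In that case $w'_i=(x+a,\,s+f(x+a))$.

Let $\cF_0$ be generated by $S_2$ and $S_3$. Obtain $\cF_i$ from $\cF_{i-1}$ by revealing $w_i=(x,y)$ and $w_i'$, and also $f(x)$ and $f(x+a)$ if the tile moves. Under $\P$, given $\cF_{i-1}$, the values of $f$ are independent. An unrevealed value $f(x)$ is uniform among those that move no earlier tile in column $x$. The site $w_i$ is uniform on $N-i+1$ sites and independent of $f$. The kernel $\mathcal K_i$ from $w_i$ to $w'_i$ is doubly stochastic.

Under $\widetilde\P$, let $\mu_i$ and $\mu_i'$ be the distributions of $w_i$ and $w'_i$ given $\cF_{i-1}$, and let $\sigma_i$ be the distribution of $z_i$ given $z_1,\dots,z_{i-1}$. Define
\[
\mathcal Q_i:=\sum_{v,v'}\mathcal K_i(v,v')\Big(\sqrt{\mu_i(v)}-\sqrt{\mu_i'(v')}\Big)^2 .
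\]
Consider the conditional relative entropy of $(w_i,w_i')$ under $\widetilde\P$ with respect to $\P$. Subtract half the relative entropy of each of $\mu_i$ and $\mu_i'$ with respect to the uniform distribution on its $N-i+1$ available sites. By Jensen's inequality, what remains is at least
\[
-\log\sum_{v,v'}\mathcal K_i(v,v')\sqrt{\mu_i(v)\mu'_i(v')}\ge\tfrac12\mathcal Q_i .
\]
By the chain rule, the mean relative entropies of the $\mu'_i$ sum to at least $D_1$. Those of the $\mu_i$ sum to at least $D_0+\sum_i\widetilde\E D(\mu_i\re\sigma_i\circ S)$. Relative entropy dominates squared Hellinger distance, so (\ref{tilt}) gives
\begin{equation}\label{budget}
\sum_{i=1}^q\widetilde\E\Big[\mathcal Q_i+\big\|\sqrt{\mu_i}-\sqrt{\sigma_i\circ S}\big\|^2\Big]\le2\gamma.
\end{equation}
Here and below, norms are taken with respect to counting measure on $\Omega$. We shall contradict (\ref{budget}).

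Let $\alpha:=m^{-6}$. Call a site $(x,y)$ {\it good at step $i$} if all of the following hold:
\begin{itemize}
\item column $x$ holds at most $\alpha n$ of $w_1,\dots,w_{i-1}$;
\item none of these is at a site $(x,y')$ with $y-y'\in R-R$;
\item the value $f(x)$ has not been revealed in $\cF_{i-1}$.
\end{itemize}
A column that has a good site has at least $(1-m^2\alpha)n$ of them. If $(x,y)$ is good and $s\in R$, then $f(x)=y-s$ has conditional $\P$-probability at least $1/n$. The destination then has a distribution that does not depend on $y$. So column $x$ contributes at least
\[
p\min_{\beta\in\mathbb R}\ \sum_{y:\,(x,y)\text{ good}}\Big(\sqrt{\mu_i(x,y)}-\beta\Big)^2
\]
to $\mathcal Q_i$. Let $\Pi$ be the projection that averages a function over each column. Summing over $x$ gives
\begin{equation}\label{variance}
\mathcal Q_i\ge p\Big[\mu_i(\text{good sites})-\|\Pi\sqrt{\mu_i}\|^2-2m^2\alpha\Big].
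\end{equation}

We next show that, outside a rare event, $w_i$ is good at step $i$ for all but $Cq\ell^{-2}$ values of $i$. We take the three conditions in turn.

Call a line {\it heavy} if it holds more than $\alpha n$ of the $q$ tiles. There are at most $h:=q/(\alpha n)$ heavy lines in each direction. Fix a set of at most $h$ lines crossing those of a sweep. The number of tiles that the sweep sends into them is a sum of independent terms in $[0,h]$, with mean at most $qh/n\le\alpha q/e^2$. By Chernoff's bound it exceeds $\alpha q$ with probability at most $e^{-\alpha^2n}$. There are at most $N^h\le e^{\alpha^2n/2}$ such sets, and $\alpha^2n/2\ge pq$. So, outside a rare event, at most $\alpha q$ tiles of $S_3^{-1}z$ are in heavy rows, and at most $\alpha q$ tiles of $w$ are in heavy columns.

Now fix $S_3$ and consider the tiles whose rows are not heavy. Count the pairs of them that $S_2^{-1}$ places in a common column with a difference in $R-R$. The mean count is at most $m^2\alpha q$. Changing the shift of a row with $k\le\alpha n$ tiles changes the count by at most $m^2k$. By the bounded differences inequality, the count exceeds its mean by $q\ell^{-2}$ with probability at most $\exp(-2q/(m^4\alpha n\ell^4))\le e^{-pq}$. The tiles in heavy rows belong to at most $m^2\alpha q$ further pairs.

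Lastly, given $w$, the number of columns in which a tile moves is a sum of independent indicators with mean at most $pq$. Outside a rare event, at most $15pq$ values of $f$ are ever revealed. Those of their columns that are not heavy hold at most $15m\alpha q$ tiles. This proves that
\begin{equation}\label{good}
\frac1q\sum_i\widetilde\E\,\mu_i(\text{good sites})\ge1-C\ell^{-2}.
\end{equation}

It remains to bound $\|\Pi\sqrt{\mu_i}\|$. Put $\beta_i:=N^{-1/2}\sum_v\sqrt{\sigma_i(v)}$. Fix $z$ and $S_3$, and let $\psi:=\sqrt{\sigma_i\circ S_3}$, a unit vector. The rows of $S_2$ are shifted independently under $\P$, so $\E\|\Pi(\psi\circ S_2)\|^2\le\beta_i^2+1/n$. Changing the shift of row $y$ changes this norm by at most $2\|\psi(\cdot,y)\|/\sqrt n$. By the bounded differences inequality, it exceeds its mean by $\ell^{-2}$ with probability at most $\exp(-n\ell^{-4}/2)$, which makes this a rare event. Together with (\ref{budget}), this gives
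\begin{equation}\label{proj}
\frac1q\sum_i\widetilde\E\|\Pi\sqrt{\mu_i}\|^2\le\frac1q\sum_i\widetilde\E\beta_i^2+C\ell^{-2}+2\sqrt{2\gamma/q}.
\end{equation}
The relative entropy of $\sigma_i$ with respect to the uniform distribution on $\Omega$ is at most $C\ell(1-\beta_i)$, because $x\log x-x+1\le C\ell(\sqrt x-1)^2$ for $0\le x\le N$. The means of these relative entropies sum to at least $D_0\ge q/10$. So the right side of (\ref{proj}) is at most $1-c/\ell$. Now (\ref{variance}) and (\ref{good}) give $\sum_i\widetilde\E\mathcal Q_i\ge cpq/\ell$. This contradicts (\ref{budget}), since $\gamma=pq/\ell^3$.
\end{proof}

The last of the relative entropy will be removed by a spectral gap.

\begin{lemma}\label{gap}
If $A$ is a product of $t_0+1$ sweeps and $\rho_\lambda$ is nontrivial on $\G$, then $\|\E\rho_\lambda(A)\|\le1-c$.
\end{lemma}
\begin{proof}
Suppose first that $\lambda_1\ge N-n$. Subtract the uniform kernel from the transition kernel on $n$-tuples. By Lemma \ref{ntiles}, the result has absolute row sums at most $2N^{-10}$, and its absolute column sums are at most $2$. So its norm is at most $2N^{-5}$. If $\lambda_1'\ge N-n$ and $\G$ is the alternating group, the same bound applies. If $\lambda'_1\ge N-n$ and $\G$ is the symmetric group, apply this argument to the kernel $\E[\mathrm{sgn}(A)\one(Az=z')]$.

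Now suppose that the depth exceeds $n$. Let $g_2$ be as in the proof of Theorem \ref{smallgain}. For a unit vector $v$ put $w:=\E\rho_\lambda(A)v$, so that $\E\|\rho_\lambda(A)v-w\|^2=1-\|w\|^2$. Since $g_2A$ has the same distribution as $A$, the triangle inequality gives
\[
\E\|\rho_\lambda(g_2)w-w\|^2\le4(1-\|w\|^2).
\]
By Lemma \ref{ntiles} and Theorem \ref{char}, the left side is at least $2(1-e^{-b_0}-o(1))\|w\|^2$. Hence $\|w\|\le1-c$.
\end{proof}

\section{Applying the entropy theorems to find the mixing time}\label{payoff}

\begin{proof}[Proof of Theorem \ref{main}]
If $t\le\tau-1$, then $A_t\xi$ has at most $|\cS|n^{nt}\le N!\,n^{-n}$ possible values. Each has probability at most $2/N!$ for $A_\infty\xi$. This gives the lower bound.

For the upper bound we run the shuffle in four phases. Each of the last three begins by conditioning the current deck on an upper bound for its density. By (\ref{markov}), this changes its distribution by $o(1)$ in total variation. Sweeps do not increase the maximum of the density.

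\medskip\noindent{\bf Phase 1.}
Initially the relative entropy is $\tau n\log n\le N\ell$. After $t$ sweeps, every possible deck has probability at least $n^{-nt}/|\cS|$. So the density is at least $\exp((\tau-t)n\log n)$ on its support. Apply words of length $T$ for as long as $(\tau-t)n\log n\ge N\ell^{0.95}$. This stops at a time $t_1\le\tau$. By Theorem \ref{gain}(a), the relative entropy is then at most
\[
(\tau-t_1)n\log n+\ell^{-0.08}N\ell\le2N\ell^{0.95}.
\]

\noindent{\bf Phase 2.}
Condition so that the density is at most $\exp(N\ell^{0.96})$. Apply Lemma \ref{levels} and Theorem \ref{gain}(b). While the relative entropy exceeds $3N\ell^{-320}$, each word of length $T$ multiplies it by at most $1-\ell^{0.02}T/(4n)$. So it reaches this value within $O(n\ell^{-0.02}\log\ell)$ sweeps.

\medskip\noindent{\bf Phase 3.}
Condition so that the density is at most $\exp(N\ell^{-315})$. Apply Lemma \ref{levels} and Theorem \ref{smallgain}. While the relative entropy exceeds $3n\ell^{-5}$, each word of length $t_0+1$ multiplies it by at most $1-\ell^7/(2n)$. So it reaches this value within $O(n\ell^{-5})$ sweeps.

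\medskip\noindent{\bf Phase 4.}
Condition so that the density is at most $\exp(n\ell^{-4})$, and call the resulting deck $\xi'$. By Lemma \ref{gap}, after $O(n\ell^{-3})$ more sweeps its density is within $o(1)$ in $L^2$ of the density of $A_\infty\xi'$. Every sweep lies in $\G$, and the three conditionings cost $o(1)$. So $A_\infty\xi'$ is within $o(1)$ of $A_\infty\xi$ in total variation.

\medskip
The four phases take at most $\tau+n/(\log n)^{1/100}$ sweeps. Since $d(t)$ is nonincreasing, the theorem follows.
\end{proof}

\end{document}
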